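\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, amsfonts}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bM}{\mathbf M}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\sT}{\mathsf T}
\newcommand{\PP}{\mathbb P}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\depth}{depth}

\begin{document}

\title[Higher secant varieties to rational surfaces]{The $(2g+1+p)$-theorem for higher secant varieties to rational surfaces}
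\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Green's $(2g+1+p)$-theorem on syzygies of curves was extended to their higher secant varieties by Ein, Niu and Park. We prove that the same degree bound works for rational surfaces: if a complete $(q-1)$-very ample embedding has sectional genus $g$ and degree at least $2g+2q+p-1$, then the cone over the $q$-secant variety has rational singularities, and property $N_{q+1,p}$ holds. The bound is sharp for anticanonical surfaces with $g\geq q$. For the $d$-th Veronese surface we remove the very ampleness assumption. Leaving aside $(d,q)=(6,9)$, the cone over a proper $q$-secant variety has rational singularities if and only if $2q<3d$, and in this range property $N_{q+1,3d-2q-1}$ holds. The main tool is a reciprocity between two Hilbert schemes of points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

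A projective variety whose degree is large relative to its sectional genus has simple equations and syzygies. Three precise forms of this principle are the following:
\begin{itemize}
\item M.~Green's theorem that a linearly normal smooth curve of genus $g$ and degree at least $2g+1+p$ satisfies property $N_p$ (\cite{Gr});
\item Gallego-Purnaprajna's theorem that the same bound holds for rational surfaces of sectional genus $g$, and is optimal for anticanonical ones (\cite{GP}); and
\item property $N_{3d-3}$ for the Veronese surface $\nu_d(\PP^2)$, together with the failure of $N_{3d-2}$ for $d\geq3$ (\cite{Bi}, \cite{OP}).
\end{itemize}

We work over $\mathbb C$. The {\it $q$-secant variety} $S^q(X)$ to $X\subseteq\PP^r$ is the closure of the union of the $(q-1)$-planes spanned by $q$ points of $X$. Write $\beta_{i,j}$ for the number of minimal $i$-th syzygies of degree $i+j$ of its homogeneous coordinate ring. No equation of $S^q(X)$ has degree below $q+1$, and {\it property $N_{q+1,p}$} means that $\beta_{i,j}=0$ for $i\leq p$ and $j>q$. Thus the ideal is generated by $(q+1)$-forms if $p\geq1$, their relations are linear if $p\geq2$, and so on.

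Choe and Kwak \cite{CK} proposed, under the name of {\it matryoshka structure}, that the basic theorems on projective varieties should reappear for every $S^q(X)$. They confirmed this for varieties of minimal degree and del Pezzo varieties, which have sectional genus zero and one. In arbitrary genus, the model result is the theorem of Ein, Niu and Park \cite{ENP}: for a linearly normal smooth curve of degree at least $2g+2q+p-1$, the $q$-secant variety is arithmetically Cohen-Macaulay and satisfies property $N_{q+1,p}$.

For surfaces, Choi, Lacini, Park and Sheridan \cite{CLPS} obtained projective normality and property $N_{q+1,p}$ for sufficiently positive embeddings, as well as rational singularities when $H^1(\cO_X)=H^2(\cO_X)=0$. Their theorem for general $q$ is not effective. Effective bounds, in all dimensions, were found by Choi-Park \cite{CP} for projective normality when $q=2,3$, and by Lacini \cite{Lac} for syzygies when $q=2$.

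Our first theorem gives the sharp bound for rational surfaces, for all $q$ and $p$. Recall that a line bundle is {\it $(q-1)$-very ample} if every subscheme of length $q$ imposes independent conditions on its sections. For $q\leq2$, every very ample line bundle has this property.

\begin{Thm}\label{main}
Let $X\subseteq\PP^r$ be a linearly normal smooth rational surface of sectional genus $g$ such that $\cO_X(1)$ is $(q-1)$-very ample. Suppose that for an integer $p\geq0$,
$$
\deg X\geq 2g+2q+p-1,
$$
or equivalently, $-K_X\cdot\cO_X(1)\geq2q+p+1$. Then the following hold:
\begin{enumerate}[\normalfont (1)]
\item The affine cone over $S^q(X)$ has rational singularities. In particular, $S^q(X)$ is projectively normal and arithmetically Cohen-Macaulay.
\item $S^q(X)$ satisfies property $N_{q+1,p}$, and $\operatorname{reg}S^q(X)\leq2q+1$.
\item If the degree bound is an equality, $q\leq g$ and $|-K_X|\neq\emptyset$, then $\beta_{p+1,2q}\neq0$, so that property $N_{q+1,p+1}$ fails.
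\end{enumerate}
\end{Thm}

\noindent In the situation of (3), the Betti table begins as follows, where each $\ast$ may be zero or not:
$$
\begin{array}{c|cccccc}
 & 0 & 1 & \cdots & p & p+1 & \cdots\\ \hline
0 & 1 & - & \cdots & - & - & \cdots\\
q & - & \ast & \cdots & \ast & \ast & \cdots\\
\vdots & - & - & \cdots & - & \ast & \cdots\\
2q & - & - & \cdots & - & \neq0 & \cdots
\end{array}
$$

The most studied example is $X=\nu_d(\PP^2)$, for which $S^q(X)$ parametrizes ternary forms of degree $d$ and border rank at most $q$. Geramita conjectured that secant varieties to Veronese varieties are arithmetically Cohen-Macaulay \cite[p.~55]{Ge}, and Kanev proved this for $q=2$ \cite{Ka}. For prime ideals in some small cases, see Furukawa-Han \cite{FH}. Theorem \ref{main} covers $q\leq d+1$ at most. We go further and determine the exact range.

\begin{Thm}\label{veronese}
Let $X=\nu_d(\PP^2)\subseteq\PP^r$.
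\begin{enumerate}[\normalfont (1)]
\item If $2q<3d$, then the affine cone over $S^q(X)$ has rational singularities. Hence $S^q(X)$ is projectively normal and arithmetically Cohen-Macaulay.
\item If $2q<3d$, then $S^q(X)$ satisfies property $N_{q+1,3d-2q-1}$. If moreover $q\leq\binom{d-1}{2}$, then it does not satisfy property $N_{q+1,3d-2q}$.
\item If $2q\geq3d$, $S^q(X)\neq\PP^r$ and $(d,q)\neq(6,9)$, then the affine cone over $S^q(X)$ does not have rational singularities.
\end{enumerate}
\end{Thm}

\noindent In particular, the prime ideal of ternary forms of degree $d$ and border rank at most $q$ is generated in degree $q+1$ whenever $2q\leq3d-2$. For comparison with earlier bounds, take $q=2$. Then \cite{Lac} gives property $N_{3,p}$ for $d\geq6p+25$, while the correct condition for $d\geq4$ turns out to be $3d\geq p+5$.

Let us explain the method. By the Kempf-Weyman technique, everything is governed by the groups $H^j(X^{[q]},\bigwedge^kM)$, $0\leq j\leq2q$, where $X^{[q]}$ is the Hilbert scheme of points and $M$ is the bundle of linear forms vanishing on a subscheme. We compute these groups from the ideal of the incidence locus in $X^{[q]}\times X^{[k]}$, and push this ideal forward to the other factor. This controls all degrees $j\leq q$ without any positivity. The degrees $j>q$ are Serre dual to low degrees, where the same reciprocity and a dimension count give the sharp vanishing.

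For $q=1$, the reciprocity is essentially Voisin's description of Koszul cohomology \cite{Vo} (see also \cite{EL}), and the argument reduces to Green's duality and vanishing theorems \cite{Gr}. For curves, where the incidence locus is a divisor, an exchange of two symmetric products is used in \cite{CKP}. On a surface the incidence locus has codimension two, and we handle it by Haiman's theorems \cite{H1}, \cite{H2}.

Section 2 sets up the Kempf-Weyman complex. Section 3 contains the reciprocity and the vanishing theorem, from which Theorem \ref{main} is deduced in Section 4. In Section 5 we replace $(\PP^2)^{[q]}$ by a birational model and prove Theorem \ref{veronese}. A few remarks and questions close the paper.

\section{Higher secant varieties and Hilbert schemes}

\noindent{\bf Notation.} The following is used throughout:
\begin{itemize}
\item $X$ is a smooth projective rational surface, and $L$ is a very ample line bundle of sectional genus $g$ with $c:=-K_X\cdot L=L^2-2g+2>0$.
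\item $V=H^0(X,L)$, $S=\Sym V$ and $N=\omega_X\otimes L$.
\item $C^q(X)\subseteq V^\ast$ is the affine cone over $S^q(X)$, where $1\leq q\leq\dim V$.
\item For a line bundle $A$ on $X$, $A^{[k]}$ is the tautological bundle on $X^{[k]}$, and $A_{(k)}$ is the line bundle on $X^{[k]}$ induced by $A^{\boxtimes k}$. We put $\delta_k=\det\cO_X^{[k]}$.
\item $\cI$ is the universal ideal sheaf on $X^{[k]}\times X$, and
$$
\bM_{k,A}=R\pr_{1\ast}(\cI\otimes\pr_2^\ast A).
$$
This is a perfect complex on $X^{[k]}$ with derived fiber $R\Gamma(X,I_\xi\otimes A)$ at $\xi$.
\item For a complex $G$, $\Sym^kG$ and $\bigwedge^kG$ are the invariant and alternating summands of its $k$-th derived tensor power.
\end{itemize}
Restriction to a smooth hyperplane section shows that $L$ has no higher cohomology, and neither does $N$ by Kodaira vanishing. So Riemann-Roch gives
$$
\dim V=g+c\quad\text{and}\quad h^0(X,N)=g.
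$$
Recall that $X^{[k]}$ is smooth of dimension $2k$, with $\det A^{[k]}=A_{(k)}\otimes\delta_k$ and $\omega_{X^{[k]}}=(\omega_X)_{(k)}$. Hence
\begin{equation}\label{canonical}
\omega_{X^{[q]}}\otimes\det L^{[q]}=\det N^{[q]}.
\end{equation}
By Brian\c con's theorem \cite{Br}, the subschemes of length $m$ supported at a given point form an irreducible variety of dimension $m-1$, whose general member is curvilinear.

\subsection{The Kempf-Weyman complex}

\begin{Def}
A {\it $q$-secant model} is a smooth proper algebraic space $W$ with a birational map to $X^{[q]}$, together with a subbundle $M_W\subseteq V\otimes\cO_W$ whose fiber at a general $Z$ is $H^0(X,I_Z\otimes L)$. We write $E_W$ for the quotient bundle, and set
$$
\sT_{i,j}=H^j(W,\textstyle\bigwedge^{i+j}M_W),\qquad i\in\mathbb Z,\ j\geq0.
$$
\end{Def}

Any two models are dominated by a smooth projective one, so $\sT_{i,j}$ does not depend on $W$. If $L$ is $(q-1)$-very ample, then $X^{[q]}$ itself is a model, with $M_W=\bM_{q,L}$ and $E_W=L^{[q]}$. As $M_W$ has rank $g+c-q$, Serre duality reads
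\begin{equation}\label{serre}
\sT_{i,j}^\ast=H^{2q-j}(W,\textstyle\bigwedge^{g+c-q-i-j}M_W\otimes\det E_W\otimes\omega_W).
\end{equation}

\begin{Prop}\label{KW}
Consider the condition
\begin{equation}\label{star}
\sT_{i,j}=0\quad\text{for all }i\leq0\text{ and all }j\text{ with }(i,j)\neq(0,0).
\end{equation}
\begin{enumerate}[\normalfont (1)]
\item If \eqref{star} holds, then $C^q(X)$ has rational singularities, and the Betti numbers of $S^q(X)$ are $\beta_{i,j}=\dim\sT_{i,j}$.
\item If $C^q(X)$ has rational singularities, and a general point of $S^q(X)$ lies in the span of a unique set of $q$ points of $X$, then \eqref{star} holds.
\end{enumerate}
\end{Prop}

\begin{proof}
Take $W$ projective, and let $\widetilde C\subseteq V^\ast\times W$ be the total space of $E_W^\ast$. The projection $f:\widetilde C\to C^q(X)$ is proper and surjective. By \cite[Theorem 5.1.2]{We}, $R\Gamma(\widetilde C,\cO)$ is represented by a minimal complex of graded free $S$-modules with terms
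$$
F_i=\bigoplus_j\sT_{i,j}\otimes S(-i-j).
$$
Condition \eqref{star} says that $F_0=S$ and $F_i=0$ for $i<0$. By minimality, this is equivalent to $Rf_\ast\cO_{\widetilde C}=\cO_{C^q(X)}$, and then $F_\bullet$ is the minimal free resolution of the coordinate ring. Kov\'acs' criterion \cite[Theorem 1]{Ko} states that the target of a morphism $f$ from a smooth variety has rational singularities if $\cO\to Rf_\ast\cO$ has a left inverse. This gives (1). In (2), $f$ is a resolution of singularities, so $Rf_\ast\cO_{\widetilde C}=\cO_{C^q(X)}$.
\end{proof}

\subsection{Depth of complexes}

Let $G$ be a perfect complex on a smooth variety, and $y$ a not necessarily closed point of its support. The Auslander-Buchsbaum formula for complexes (see \cite{FI}) is
\begin{equation}\label{AB}
\depth G_y=\dim\cO_y+\min\{j:H^j(G\otimes^Lk(y))\neq0\},
\end{equation}
where $\depth G_y$ is the lowest degree in which $G_y$ has local cohomology.

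\begin{Lem}\label{acyclic}
Let $n$ be an integer. If $H^j(G\otimes^Lk(y))=0$ for all points $y$ and all $j<n-\dim\cO_y$, then $\mathcal H^j(G)=0$ for all $j<n$.
\end{Lem}

\begin{proof}
Let $\mathcal H^j(G)$ be the lowest nonzero cohomology sheaf, and $y$ one of its associated points. Then $j=\depth G_y\geq n$ by \eqref{AB}.
\end{proof}

\subsection{Isospectral Hilbert schemes}

Let $Y_k$ be the reduced fiber product of $X^{[k]}$ and $X^k$ over the symmetric product. The symmetric group $\fS_k$ acts on it, and there are projections
$$
\tau:Y_k\to X^{[k]}\quad\text{and}\quad\pi:Y_k\to X^k.
$$

\begin{Thm}[Haiman \cite{H1}, \cite{H2}; see {\cite[Section 1]{Sc}} for arbitrary smooth surfaces]\label{haiman}
The variety $Y_k$ is normal and Gorenstein, the quotient map $\tau$ is finite and flat, and $R\pi_\ast\cO_{Y_k}=\cO_{X^k}$.
\end{Thm}

Let $\Delta\subset Y_k$ be the ramification divisor of $\tau$. The alternating part of $\tau_\ast\cO_{Y_k}$ is $\delta_k$, and $\tau^\ast\delta_k\otimes\sgn=\cO(-\Delta)$ equivariantly; both are checked in codimension one, where only two points collide. So for an equivariant complex $G$ on $Y_k$,
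\begin{equation}\label{vandermonde}
(\tau_\ast G)^{\sgn}=(\tau_\ast G(\Delta))^{\fS_k}\otimes\delta_k.
\end{equation}
Moreover $\omega_{Y_k}=\pi^\ast\omega_{X^k}(\Delta)$, and $\Delta$ is $\pi$-exceptional. Applying Grothendieck duality to $R\pi_\ast\cO_{Y_k}=\cO_{X^k}$, we see that the natural equivariant map
\begin{equation}\label{dualhaiman}
\cO_{X^k}\to R\pi_\ast\cO_{Y_k}(\Delta)
\end{equation}
is an isomorphism.

\section{A reciprocity and a vanishing theorem}

\subsection{The incidence ideal}

Let $\cJ$ be the ideal sheaf of the reduced and irreducible subvariety
$$
\Gamma=\{(Z,\xi):Z\cap\xi\neq\emptyset\}\subset X^{[q]}\times X^{[k]}.
$$
(For $k=0$ we put $\cJ=\cO$.) The definition of $\cJ$ is symmetric in $q$ and $k$, but it also has an asymmetric description. For $1\leq a\leq k$, let $\cI_a$ be the derived pullback of $\cI$ to $X^{[q]}\times Y_k$ by the $a$-th projection $Y_k\to X$. Put
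$$
\mathcal P=\cI_1\otimes^L\cdots\otimes^L\cI_k.
$$

\begin{Lem}\label{incidence}
We have $((\mathrm{id}\times\tau)_\ast\mathcal P)^{\sgn}=\cJ\otimes\delta_k$.
\end{Lem}

\begin{proof}
Write $G=(\mathrm{id}\times\tau)_\ast\mathcal P$. It is perfect since $\tau$ is finite and flat, and the natural map $G\to(\mathrm{id}\times\tau)_\ast\cO$ is an isomorphism outside $\Gamma$.

Let $\mu(Z,\xi)$ be the length of the part of $\xi$ supported on $Z$. The sheaf $\cI$ has projective dimension one, and at any point over $(Z,\xi)$ all but $\mu$ of the factors $\cI_a$ are trivial. So the derived fiber of $G$ at $(Z,\xi)$ lies in degrees $[-\mu,0]$. On the other hand, consider the pairs with exactly $s$ common points, at which $Z$ has lengths $a_1,\ldots,a_s$ and $\xi$ has lengths $b_1,\ldots,b_s$. By Brian\c con's theorem, they form a locus of codimension $\sum(a_i+b_i)=\mu+\sum a_i$. Hence
$$
\dim\cO_y\geq\mu(y)+1\quad\text{for every point }y\in\Gamma,
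$$
where $\mu(y)$ is the general value of $\mu$ on the closure of $y$. Equality holds only when a general pair $(Z,\xi)$ in this closure is of the following type:
\begin{itemize}
\item[$(\dagger)$] $Z$ is reduced and meets $\xi$ in one point $x$, and $\xi$ is curvilinear of length $\mu$ at $x$ and reduced elsewhere.
\end{itemize}

By Lemma \ref{acyclic} and \eqref{AB}, $G$ is a sheaf of positive depth at all points of $\Gamma$. It is therefore torsion free, and it is the direct image of the product of the ideals generated by the $\cI_a$. Thus $G^{\sgn}=\cJ'\otimes\delta_k$ for an ideal sheaf $\cJ'$ cosupported in $\Gamma$. At an associated point $y$ of $\cO/\cJ'$ we have $\depth\cJ'_y=1$, which forces $\dim\cO_y=\mu(y)+1$. It is now enough to show that $\cJ'=\cJ$ near each pair of type $(\dagger)$. Indeed, $\cO/\cJ'$ is then reduced at all of its associated points, and its support contains the general point of $\Gamma$.

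Choose analytic coordinates $(u,v)$ at $x$ in which the nearby subschemes of length $\mu$ have ideals $(f(u),v-h(u))$, with $f$ monic of degree $\mu$ and $\deg h<\mu$. A local branch of $Y_k$ has stabilizer $\fS_\mu$, and is obtained by adjoining the roots $u_1,\ldots,u_\mu$ of $f$. Let $(u_0,v_0)$ be the point of $Z$ near $x$, and put
$$
w_a=u_a-u_0,\qquad w=w_1\cdots w_\mu=\pm f(u_0),\qquad t=h(u_0)-v_0.
$$
Then $\cJ=(w,t)$, while the product ideal is $P=\prod_a(w_a,t)$. The alternating functions are the invariant multiples of the Vandermonde determinant $D$ of $w_1,\ldots,w_\mu$. Since $P\subseteq(w,t)$, we have $P^{\sgn}\subseteq D\cdot\cJ$. Conversely $wD\in P$, and also $tD\in P$ because each monomial of $D$ involves $\mu-1$ distinct variables. So $P^{\sgn}=D\cdot\cJ$, as required.
\end{proof}

\begin{Prop}\label{push}
For any line bundle $A$ on $X$,
$$
R\pr_{1\ast}(\cJ\otimes\pr_2^\ast\det A^{[k]})=\textstyle\bigwedge^k\bM_{q,A}\quad\text{and}\quad R\pr_{1\ast}\cJ=\Sym^k\bM_{q,\cO_X}.
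$$
\end{Prop}

\begin{proof}
By Theorem \ref{haiman}, the projection formula and the K\"unneth formula, the derived direct image of $\mathcal P\otimes\pi^\ast A^{\boxtimes k}$ on $X^{[q]}$ is $\bM_{q,A}^{\otimes k}$, with $\fS_k$ permuting the factors. Taking alternating parts and using Lemma \ref{incidence}, we get the first formula. In the same way, \eqref{dualhaiman} shows that $\mathcal P(\Delta)$ has derived direct image $\bM_{q,\cO_X}^{\otimes k}$. By \eqref{vandermonde} and Lemma \ref{incidence}, the invariant part of $(\mathrm{id}\times\tau)_\ast\mathcal P(\Delta)$ is $\cJ$. This gives the second formula.
\end{proof}

\begin{Thm}[Reciprocity]\label{reciprocity}
For all $j$, we have
\begin{enumerate}[\normalfont (1)]
\item for $k\geq1$,
$$
H^j(X^{[q]},\textstyle\bigwedge^k\bM_{q,L})=H^{j-q}(X^{[k]},\bigwedge^q(\cO_X^{[k]}/\cO)\otimes\det L^{[k]});
$$
\item for $k\geq0$,
$$
H^j(X^{[q]},\textstyle\bigwedge^k\bM_{q,L}\otimes\det N^{[q]})=H^j(X^{[k]},\bigwedge^q\bM_{k,N}\otimes\det L^{[k]}).
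$$
\end{enumerate}
\end{Thm}

\begin{proof}
Compute the cohomology of
$$
\cJ\otimes(\cO\boxtimes\det L^{[k]})\quad\text{and}\quad\cJ\otimes(\det N^{[q]}\boxtimes\det L^{[k]})
$$
through each of the two projections, using Proposition \ref{push}. For (1), note that $R\Gamma(X,\cO_X)=\mathbb C$. Thus $\bM_{k,\cO_X}=(\cO_X^{[k]}/\cO)[-1]$, and its $q$-th symmetric power is $\bigwedge^q(\cO_X^{[k]}/\cO)[-q]$.
\end{proof}

\subsection{A vanishing theorem}

No higher very ampleness is assumed in the next statement.

\begin{Thm}[Vanishing in low degrees]\label{vanishing}
Let $k\geq0$.
\begin{enumerate}[\normalfont (1)]
\item If $(j,k)\neq(0,0)$, and either $j<q$ or $j=q\geq k$, then
$$
H^j(X^{[q]},\textstyle\bigwedge^k\bM_{q,L})=0.
$$
\item If $j<\min\{q,\,q+k-g\}$, then
$$
H^j(X^{[q]},\textstyle\bigwedge^k\bM_{q,L}\otimes\det N^{[q]})=0.
$$
\end{enumerate}
\end{Thm}

\begin{proof}
(1) For $k=0$, use $R\Gamma(X^{[q]},\cO)=\mathbb C$. For $k\geq1$, use Theorem \ref{reciprocity}(1) and the fact that $\cO_X^{[k]}/\cO$ is a vector bundle of rank $k-1$.

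(2) By Theorem \ref{reciprocity}(2), it suffices to check the hypothesis of Lemma \ref{acyclic} for $G=\bigwedge^q\bM_{k,N}$ and $n=\min\{q,q+k-g\}$. Let $y$ be a point of $X^{[k]}$, let $\xi$ be a general closed point of its closure, and put $h=h^0(I_\xi\otimes N)$. In degree $j$, the derived fiber of $G$ at $\xi$ has cohomology
$$
\textstyle\bigwedge^{q-j}H^0(I_\xi\otimes N)\otimes\Sym^jH^1(I_\xi\otimes N).
$$
This vanishes for $j<q-h$, which settles the case $h=0$. For $h\geq1$ we need to show that $\dim\cO_y\geq k-g+h$.

Let $x_1,\ldots,x_s$ be the points of the support of $\xi$, and impose them on $H^0(X,N)$ one at a time. The dimension starts at $g$ and stays at least $h$, so it drops at most $g-h$ times. At every other step, $x_a$ is a base point of a nonempty linear system determined by $x_1,\ldots,x_{a-1}$, and so varies in dimension at most one. Thus the support of $\xi$ depends on at most $s+g-h$ parameters. For a fixed support there are at most $k-s$ further parameters, by Brian\c con's theorem. The closure of $y$ therefore has dimension at most $k+g-h$, as desired.
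\end{proof}

\section{The $(2g+1+p)$-theorem for higher secant varieties}

We isolate the property of a model that allows Theorem \ref{vanishing} to be applied.

\begin{Def}
A $q$-secant model $W$ is {\it good} if for all $k\geq0$ and $j\leq q$,
\begin{align*}
H^j(W,\textstyle\bigwedge^kM_W)&\cong H^j(X^{[q]},\textstyle\bigwedge^k\bM_{q,L}),\\
H^j(W,\textstyle\bigwedge^kM_W\otimes\det E_W\otimes\omega_W)&\cong H^j(X^{[q]},\textstyle\bigwedge^k\bM_{q,L}\otimes\det N^{[q]}).
\end{align*}
\end{Def}

If $L$ is $(q-1)$-very ample, then $X^{[q]}$ is a good model by \eqref{canonical}.

\begin{Prop}\label{good}
Suppose that a good $q$-secant model exists and that $c>2q$. Then $C^q(X)$ has rational singularities, $\beta_{i,j}=\dim\sT_{i,j}$, and $S^q(X)$ satisfies property $N_{q+1,c-2q-1}$.
\end{Prop}

\begin{proof}
Theorem \ref{vanishing}(1) gives $\sT_{i,j}=0$ for $j\leq q$, $i\leq0$ and $(i,j)\neq(0,0)$. Now let $j>q$, and put $k=g+c-q-i-j$. By \eqref{serre} and Theorem \ref{vanishing}(2), $\sT_{i,j}$ vanishes as soon as
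$$
2q-j<q+k-g=c-i-j,
$$
that is, for $i<c-2q$. This range includes all $i\leq0$, so \eqref{star} holds, and Proposition \ref{KW}(1) completes the proof.
\end{proof}

The first nonlinear syzygy comes from an anticanonical curve.

\begin{Prop}[Nonvanishing]\label{nonvanishing}
Suppose that $q\leq g$, and that either
\begin{enumerate}[\normalfont (1)]
\item $L$ is $(q-1)$-very ample and $|-K_X|\neq\emptyset$; or
\item $|-K_X|$ is base point free.
\end{enumerate}
Then $\sT_{c-2q,2q}\neq0$.
\end{Prop}

\begin{proof}
Choose a model with a morphism $\rho:W\to X^{[q]}$, so that $E_W$ is the image of $V\otimes\cO_W\to\rho^\ast L^{[q]}$. Since $\rho^\ast\omega_{X^{[q]}}\subseteq\omega_W$, by \eqref{serre} it is enough to find a nonzero section of $\bigwedge^{g-q}M_W\otimes\mathcal D$, where
$$
\mathcal D:=\det E_W\otimes\rho^\ast\omega_{X^{[q]}}\subseteq\rho^\ast\det N^{[q]}.
$$
Take a nonzero $\sigma\in H^0(X,\omega_X^{-1})$ and a basis $n_1,\ldots,n_g$ of $H^0(X,N)$. The comultiplication of $n_1\wedge\cdots\wedge n_g$ yields
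$$
\eta=\sum_{|\alpha|=q}\pm\Big(\bigwedge_{a\notin\alpha}\sigma n_a\Big)\otimes\Big(\bigwedge_{a\in\alpha}n_a\Big)\in{\textstyle\bigwedge^{g-q}}V\otimes H^0(X^{[q]},\det N^{[q]}),
$$
and a change of basis only rescales $\eta$. For a general $Z$ we may assume that $n_{q+1},\ldots,n_g$ span $H^0(I_Z\otimes N)$. Then exactly one term survives at $Z$, and its first factor is a nonzero element of $\bigwedge^{g-q}H^0(I_Z\otimes L)$. Hence $\rho^\ast\eta$ is nonzero and takes values in the subbundle $\bigwedge^{g-q}M_W$.

It remains to see that each $\rho^\ast\bigwedge_{a\in\alpha}n_a$ is a section of $\mathcal D$. In case (1), $\mathcal D=\rho^\ast\det N^{[q]}$. In case (2), given any $Z\in X^{[q]}$, choose $\sigma'\in H^0(X,\omega_X^{-1})$ with no zero on $Z$. It induces a generator of $\omega_{X^{[q]}}^{-1}$ near $Z$. Multiplication by this generator carries $\bigwedge_{a\in\alpha}n_a$ to $\bigwedge_{a\in\alpha}\sigma'n_a$, whose pullback lies in $\det E_W$ because $\sigma'n_a\in V$.
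\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
With $L=\cO_X(1)$, the degree bound says that $c\geq2q+p+1$. Proposition \ref{good} applies to $W=X^{[q]}$ and gives (1) and property $N_{q+1,p}$. Since $\dim W=2q$, we have $\beta_{i,j}=0$ for $j>2q$, which is the regularity bound. In (3) we have $c-2q=p+1$, so the claim is Proposition \ref{nonvanishing}.
\end{proof}

\begin{Ex}
Embed $X=\PP^1\times\PP^1$ by $|\cO(a,b)|$ with $a,b\geq q-1$ and $(a-1)(b-1)\geq q$. Then $S^q(X)$ is arithmetically Cohen-Macaulay, and it satisfies property $N_{q+1,p}$ if and only if $p\leq2a+2b-2q-1$.
\end{Ex}

\section{Higher secant varieties to Veronese surfaces}

From now on $X=\PP^2$ and $L=\cO(d)$, so that $c=3d$, $g=\binom{d-1}{2}$ and $N=\cO(d-3)$. When $q\geq d+2$, the Hilbert scheme is no longer a secant model, because $d+2$ collinear points impose dependent conditions. We will prove the following:

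\begin{Thm}\label{model}
If $d+2\leq q\leq2d$, then a good $q$-secant model exists.
\end{Thm}

The model is obtained by flipping the loci of subschemes with at least $d+2$ collinear points. These flips belong to the wall crossing studied by Arcara, Bertram, Coskun and Huizenga \cite{ABCH}. We construct the model directly, since we need to follow the cohomology along the way. Until Theorem \ref{model} is proved, we assume $d+2\leq q\leq2d$.

\subsection{A stack with two stratifications}

For $d+2\leq m\leq q$, let $P_m=X^{[q-m]}\times(\PP^2)^\ast$. To a point $(Z',\ell)\in P_m$ we attach the sheaves
$$
A=I_{Z'}(-1)\quad\text{and}\quad B=\cO_\ell(-m).
$$
Then $A\oplus B$ has the Hilbert polynomial of the ideal of $q$ points. As $Z'$ has length at most $d-2$, the sheaf $A(d-1)$ is globally generated, and $A(n)$ has no higher cohomology for $n\geq d-1$. In particular,
\begin{equation}\label{nohom}
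\Hom(A,\cO_{\ell'}(-m'))=0\quad\text{for every line $\ell'$ and every }m'\geq d+2.
\end{equation}
So $\Hom(A,B)=\Hom(B,A)=0$, and $\Ext^2(A\oplus B,A\oplus B)=0$ by Serre duality. Riemann-Roch then gives
$$
\dim\Ext^1(A,B)=m-2\quad\text{and}\quad\dim\Ext^1(B,A)=m+1.
$$

\begin{Def}
A coherent sheaf $I$ on $\PP^2$ with the Hilbert polynomial of the ideal of $q$ points is {\it admissible} if its torsion subsheaf is either zero or $\cO_\ell(-m)$ for some line $\ell$ and some $m\geq d+2$. We denote by $\fM$ the stack of admissible sheaves with an isomorphism $\det I\cong\cO$.
\end{Def}

Admissibility is an open condition. Indeed, having projective dimension at most one is open. For a flat family of such sheaves of rank one, the maximal minors of a presentation define a map $\varphi:I\to\det I$ compatible with base change, whose kernel on each fiber is the torsion. The sheaf is admissible exactly when the zero scheme of $\varphi$ contains no curve of degree at least two and $H^0(\varphi(d+1))$ is injective.

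An admissible sheaf is either an ideal sheaf or an extension of some $A$ by some $B$. Hence admissible sheaves are bounded and satisfy $\Ext^2(I,I)=0$. So $\fM$ is a smooth stack of finite type and of dimension $2q$. Its torsion free locus is identified with $X^{[q]}$ by $\varphi$.

Suppose that an admissible sheaf $I$ has a quotient $B=\cO_\ell(-m)$ with $m\geq d+2$. If $I$ has torsion, then the quotient map is nonzero on it by \eqref{nohom}. Therefore,
\begin{equation}\label{injective}
\text{the torsion of $I$ injects into $B$.}
\end{equation}
The kernel of $I\to B$ is thus torsion free, so it is of the form $A$ and $m\leq q$. By \eqref{nohom} again, $I$ has no other quotient of this kind. Consider the loci
\begin{align*}
\fM_m^+&=\{I:\text{there is an extension }0\to B\to I\to A\to0\},\\
\fM_m^-&=\{I:\text{there is an extension }0\to A\to I\to B\to0\},
\end{align*}
with $(Z',\ell)$ ranging over $P_m$. The $\fM_m^+$ partition the complement of $X^{[q]}$, and the $\fM_m^-$ are mutually disjoint. We define
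$$
W=\fM\setminus\bigcup_m\fM_m^-.
$$
In other words, $I\in W$ if and only if $\Hom(I,\cO_\ell(-m))=0$ for all $\ell$ and all $m\geq d+2$.

The stabilizer of $A\oplus B$ in $\fM$ is the group $\mathbb C^\ast$ that acts on $B$ with weight $1$ and on $A$ trivially.

\begin{Lem}\label{strata}
The unions $\bigcup_{m'\leq m}\fM_{m'}^+$ and $\bigcup_{m'\geq m}\fM_{m'}^-$ are closed. Each $\fM_m^\pm$ is a smooth locally closed substack of the form $[\mathcal V^\pm/\mathbb C^\ast]$, where $\mathcal V^\pm$ is a vector bundle of weight $\pm1$ over $P_m$. Along the zero section, the normal bundle of $\fM_m^\pm$ in $\fM$ has weight $\mp1$. The codimensions of $\fM_m^+$ and $\fM_m^-$ are $m+1$ and $m-2$, respectively.
\end{Lem}

\begin{proof}
Consider the relative Quot scheme over $\fM$ of quotients with the Hilbert polynomial of $B$. Such a quotient, modulo its finite length subsheaf, is $\cO_\ell(-m')$ with $m'\geq m$. Conversely, a quotient $\cO_\ell(-m')$ with $m'\geq m$ yields one with the polynomial of $B$ after shrinking its kernel. So the image of this Quot scheme is $\bigcup_{m'\geq m}\fM_{m'}^-$, which is thus closed. Away from the strata with $m'>m$, the map to $\fM$ is proper and injective, and it is unramified because $\Hom(A,B)=0$. Hence it is a closed immersion there. Its source is the stack of extensions of $B$ by $A$, namely $[\mathcal V^-/\mathbb C^\ast]$ with fibers $\mathcal V^-=\Ext^1(B,A)$.

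The same argument applies to quotients with the Hilbert polynomial of $A$. They exist exactly when the torsion is $\cO_\ell(-m')$ with $m'\leq m$, and we obtain $\mathcal V^+=\Ext^1(A,B)$. The normal bundles are read off from the decomposition of $\Ext^1(A\oplus B,A\oplus B)$ into its four summands.
\end{proof}

In particular, $\fM$ is irreducible, and $W$ is a dense open substack. Let $\cI$ now denote the universal sheaf on $\fM\times\PP^2$, and put
$$
\bM=R\pr_{1\ast}\cI(d)\quad\text{and}\quad\mathcal N=(\det R\pr_{1\ast}\cI(d-3))^{-1}.
$$
They restrict to $\bM_{q,L}$ and $\det N^{[q]}$ on $X^{[q]}$.

\subsection{The flipped model}

\begin{Prop}\label{proper}
The stack $W$ is a $q$-secant model with $M_W=\bM|_W$, and $\det E_W\otimes\omega_W=\mathcal N|_W$.
\end{Prop}

\begin{proof}
We first claim that a nonzero map $I_1\to I_2$ between sheaves in $W$ is an isomorphism. Its image is not torsion since $I_1\in W$, so its kernel is torsion. Suppose that the kernel is nonzero. As $I_2$ has no subsheaf of finite length, the kernel is the whole torsion $\cO_\ell(-m)$ of $I_1$. The cokernel then has the Hilbert polynomial of $\cO_\ell(-m)$, hence a quotient $\cO_{\ell'}(-m')$ with $m'\geq m$. This contradicts $I_2\in W$. So the map is injective, and it is an isomorphism by comparing Hilbert polynomials.

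It follows that $W$ has trivial stabilizers, and is an algebraic space. It is also separated: over a discrete valuation ring, an isomorphism between the generic fibers of two families extends, after rescaling, to a map that is nonzero on the special fiber, and the determinants force the scalar to be a unit.

For properness we follow Langton \cite{Lan}. Let $R$ be a complete discrete valuation ring with uniformizer $t$ and algebraically closed residue field. It is enough to extend a map from its generic point to the dense open set $W\cap X^{[q]}$. Start with the limit in $X^{[q]}$, which is a family $I^{(0)}$ in $\fM$. Whenever the special fiber of $I^{(n)}$ lies in some $\fM_{m_n}^-$, with subsheaf $A_n$ and quotient $B_n$, set $I^{(n+1)}=\ker(I^{(n)}\to B_n)$. Its special fiber is an extension of $A_n$ by $B_n$, and so is admissible. If the process continues, then $B_n$ injects into $B_{n+1}$ by \eqref{injective}, whence $m_{n+1}\leq m_n$.

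Assume that the process never stops. After renumbering, $m_n=m$ is constant and all the maps $B_n\to B_{n+1}$ are isomorphisms. These maps are multiplication by $t$ on the successive quotients $I^{(n)}/I^{(n+1)}$. Therefore $I^{(0)}/I^{(n)}$ is flat over $R/t^n$, and $\operatorname{Spec}R/t^n$ maps into $\fM_m^-$ for every $n$. Then so does $\operatorname{Spec}R$, although its generic point maps to $W$. Thus the process ends with a family in $W$.

Next, we show that $H^1(I(d))=0$ for $I\in W$. By \cite[Lemma 34]{BGI}, a scheme $Z$ of length at most $2d+1$ with $H^1(I_Z(d))\neq0$ meets some line $\ell$ in length $m\geq d+2$. Then $I_Z$ surjects onto $\cO_\ell(-m)$, so this settles the torsion free case. Now let $I$ have torsion $B=\cO_\ell(-m)$, and consider multiplication by the equation of $\ell$,
$$
H^1(I(d-1))\to H^1(I(d)).
$$
It is surjective, because its Serre dual $\Ext^1(I,\cO(-d-3))\to\Ext^1(I,\cO(-d-2))$ has as kernel a quotient of $\Hom(I,\cO_\ell(-d-2))=0$. It is also zero, because $H^1(A(d-1))=0$ makes its source a quotient of $H^1(B(d-1))$. Hence $H^1(I(d))=0$.

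Clearly $H^2(I(d))=0$, and $\varphi$ embeds $H^0(I(d))$ in $V$. So $\bM|_W$ is a subbundle of $V\otimes\cO_W$, and $W$ is a model. Finally, $\det E_W\otimes\omega_W$ and $\mathcal N$ agree on $W\cap X^{[q]}$ by \eqref{canonical}, and the complement of this set in $W$ has codimension at least two.
\end{proof}

We compare the two open substacks $X^{[q]}$ and $W$ by weights, as in the quantization theorems of Teleman \cite{Te} and Halpern-Leistner \cite{HL}.

\begin{proof}[\bf Proof of Theorem \ref{model}]
Let $G=\bigwedge^k\bM\otimes\mathcal N^\epsilon$ with $\epsilon\in\{0,1\}$. Since $q\leq2d$, by Proposition \ref{proper} it suffices to prove that
\begin{equation}\label{compare}
H^j(W,G)\cong H^j(\fM,G)\cong H^j(X^{[q]},G)\quad\text{for }j\leq2d.
\end{equation}

On the locus $P_m$ of split sheaves, $\bM$ is the sum of $H^0(A(d))$ in weight $0$ and $H^1(B(d))[-1]$ in weight $1$. The line bundle $\mathcal N$ has weight $-\chi(B(d-3))=m-d+2$. Hence
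$$
G|_{P_m}=\bigoplus_{s\geq0}G_s[-s],
$$
where $G_s$ is a vector bundle of weight $s+\epsilon(m-d+2)\geq0$.

Let $\nu$ be the normal bundle of $\fM_m^\pm$, and $e$ its rank. The local cohomology of $G$ along $\fM_m^\pm$ has an exhaustive filtration by the order of poles, with graded pieces
$$
R\Gamma(\fM_m^\pm,G\otimes\det\nu\otimes\Sym^a\nu)[-e],\qquad a\geq0.
$$
We filter each piece further by the order of vanishing along the zero section of $\mathcal V^\pm$. This filtration is finite on invariants, and its graded pieces are sums of the complexes
\begin{equation}\label{pieces}
R\Gamma\big(P_m,G_s\otimes\det\nu\otimes\Sym^a\nu\otimes\Sym^b(\mathcal V^\pm)^\ast\big)^{\mathbb C^\ast}[-e-s],\qquad b\geq0.
\end{equation}
By Lemma \ref{strata}, the bundle in \eqref{pieces} has weight
$$
s+\epsilon(m-d+2)\mp(e+a+b).
$$

For $\fM_m^-$ this weight is at least $e=m-2>0$, so all the local cohomology vanishes. Removing these strata in decreasing order of $m$ gives the first isomorphism in \eqref{compare}.

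For $\fM_m^+$ we have $e=m+1$, so the weight can be zero only if $s\geq d-1$. The local cohomology therefore lies in degrees at least $(m+1)+(d-1)\geq2d+2$. Removing these strata in increasing order of $m$ gives the second isomorphism.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{veronese}]
Suppose that $2q<3d$. If $q\leq d+1$, then $\cO(d)$ is $(q-1)$-very ample, and otherwise Theorem \ref{model} applies. In both cases a good model exists, and (1) and (2) follow from Propositions \ref{good} and \ref{nonvanishing}.

Now assume the hypotheses of (3). By the Alexander-Hirschowitz theorem \cite{AH}, the only defective cases for $\PP^2$ are $(d,q)=(2,2)$ and $(4,5)$, and they have $2q<3d$. So $S^q(X)\neq\PP^r$ means that $3q<\dim V=g+3d$, whence $q<g$. By \cite[Theorem 1.1]{COV}, a general ternary form of degree $d\geq3$ and rank $q<\frac13\dim V$ has a unique decomposition of length $q$, unless $(d,q)=(6,9)$. If $C^q(X)$ had rational singularities, then \eqref{star} would hold by Proposition \ref{KW}(2). But Proposition \ref{nonvanishing} gives $\sT_{3d-2q,2q}\neq0$ with $3d-2q\leq0$, a contradiction.
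\end{proof}

\begin{Ex}
For $(d,q)=(4,3)$ and $(5,6)$ we have $q=g$, and $S^q(X)$ has codimension $e=3d-2q$. By Theorem \ref{veronese}, it satisfies property $N_{q+1,e-1}$ but not $N_{q+1,e}$. It is thus a del Pezzo $q$-secant variety by \cite[Theorem 1.2]{CK}, which recovers examples of \cite{CK} and \cite{FH}. The first case that needs the flipped model and has $q<g$ is $(d,q)=(6,8)$. Here $S^8(X)\subset\PP^{27}$ is arithmetically Cohen-Macaulay of codimension $4$, its ideal is generated in degree $9$, and the generators have a minimal relation of degree $18$.
\end{Ex}

\medskip

\noindent{\bf Some remarks and questions.}
\begin{enumerate}[\normalfont (1)]
\item Under the hypotheses of Theorem \ref{main} or Theorem \ref{veronese}(1), the reciprocity describes the whole $(q+1)$-strand:
$$
\beta_{i,q}=h^0\big(X^{[q+i]},\textstyle\bigwedge^q(\cO_X^{[q+i]}/\cO)\otimes\det L^{[q+i]}\big).
$$
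This extends Voisin's formula for $q=1$ to higher secant varieties.

\item For curves, $(q-1)$-very ampleness follows from the degree bound. For surfaces it does not when $q\geq3$, and we have removed this assumption only for $\PP^2$. Does Theorem \ref{main} hold without it for every rational surface?

\item Theorem \ref{veronese}(3) concerns rational singularities only. We do not decide which of the varieties $S^q(\nu_d(\PP^2))$ with $2q\geq3d$ are normal or arithmetically Cohen-Macaulay.
\end{enumerate}

\end{document}
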